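\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}

\title[Local connectivity of the connectedness locus]{Local connectivity of the connectedness locus at finitely renormalizable polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the connectedness locus of polynomials of any degree is locally connected at every map which is at most finitely renormalizable and has no indifferent cycle. This extends the parameter part of Yoccoz's theorem to any number of free critical points. The proof captures the critical points on a puzzle graph one at a time, in the way a Fatou tree captures them level by level.
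\end{abstract}

\subjclass[2020]{Primary 37F46; Secondary 37F10, 37F20}
\keywords{connectedness locus, local connectivity, rigidity, puzzle, parapuzzle}
\maketitle

\section{Introduction}

Let $d\geq2$. Every polynomial of degree $d$ is affinely conjugate to a member of
$$\mathcal P_d=\{z^d+a_{d-2}z^{d-2}+\cdots+a_1z+a_0\}\cong\C^{d-1}.$$
The \emph{connectedness locus} $\mathcal C_d$ consists of the maps $f\in\mathcal P_d$ whose Julia set $J(f)$ is connected, or equivalently whose critical orbits are all bounded. It is compact and connected \cite{DH-Orsay,BH,Lav}, and $\mathcal C_2$ is the Mandelbrot set. A space is \emph{locally connected at} a point if that point has arbitrarily small connected neighborhoods, not required to be open.

Yoccoz's theorem \cite{Hub} has a dynamical half and a parameter half. If a quadratic polynomial $f\in\mathcal C_2$ has no indifferent cycle and is at most finitely renormalizable, then $J(f)$ is locally connected, and $\mathcal C_2$ is locally connected at $f$. Both halves hold in the family $z^d+c$, by Kahn--Lyubich \cite{KL} and Avila--Kahn--Lyubich--Shen \cite{AKLS}. For arbitrary polynomials, Kozlovski and van Strien \cite{KS} proved the dynamical half together with a rigidity theorem.

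To our knowledge, the parameter half has remained open for every $d\geq3$. It does not follow formally from rigidity. Rigidity says that parapuzzle pieces shrink, but a small piece might meet $\mathcal C_d$ in infinitely many components. Such behavior occurs: Lavaurs \cite{Lav} showed that $\mathcal C_3$ is not locally connected. In the quadratic family it is excluded because the boundary of a piece meets $\mathcal C_2$ in a finite set, and this fails once there are two free critical points.

The known positive results concern special parts of the parameter space. For curves with one free critical point, see Roesch \cite{Roesch} and X. Wang \cite{Wang21}. For boundaries of hyperbolic components, see Gao--Wang--Wang \cite{GWW} and Cao--Wang--Yin \cite{CWY2}. Recently, Y. Wang \cite{YWang} studied local connectivity of the bundle of filled Julia sets over the Mandelbrot set.

We call $f\in\mathcal C_d$ \emph{admissible} if it has no indifferent cycle and is at most finitely renormalizable in the sense of \cite{KS}. Attracting cycles are allowed. The first theorem is the parameter half of Yoccoz's theorem in every degree.

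\begin{theorem}\label{main}
The connectedness locus $\mathcal C_d$ is locally connected at every admissible polynomial.
\end{theorem}

\begin{remark}
The hypothesis on cycles cannot be dropped, since Lavaurs' example is at a parabolic parameter. We prove nothing at infinitely renormalizable parameters, where for $d=2$ the question is the MLC conjecture.
\end{remark}

The second theorem is a version in which the attracting dynamics is frozen. Let $\V_f$ be the set of maps near $f$ that are conformally conjugate to $f$, by a map near the identity, on a fixed trapping region in the bounded attracting basins. The precise definition is in \S\ref{sec-slice}.

\begin{theorem}\label{main-slice}
Let $f$ be admissible. Then $\V_f$ is an analytic set, and $\mathcal C_d\cap\V_f$ is locally connected at $f$. The same holds in the space of polynomials with marked critical points.
\end{theorem}

Let $\mathcal H_d$ be the hyperbolic component containing $z^d$. Let $\mathcal S_p$ be Milnor's curve of cubic polynomials with a marked critical point of period $p$ \cite{MilSp}.

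\begin{corollary}\label{coro}
\begin{enumerate}
\item $\mathcal C_d$ is locally connected at every $f\in\partial\mathcal H_d$ that has an attracting fixed point in $\C$ and no parabolic cycle.
\item For every $p\geq1$, the connectedness locus in $\mathcal S_p$ is locally connected at every admissible map.
\end{enumerate}
\end{corollary}

Our method has a parallel in the work of Cao, Wang and Yin \cite{CWY} on $\partial\mathcal H_d$. They grow a Fatou tree level by level, and each level captures a new critical point. If the growth stopped with a critical point still outside, the tree would be the filled Julia set of a polynomial-like map of lower degree, which is impossible on $\partial\mathcal H_d$ \cite[\S6.2]{CWY}.

Our argument runs in parameter space, with the puzzle graph in the role of the tree. We move inside a component of a parapuzzle piece until a critical orbit hits the graph, keep that relation, and move on. If the process stopped with a critical point still free, we would get an isolated compact set on a neighborhood of which the free critical orbits define proper holomorphic maps. The free critical values would then take every external angle, although the puzzle forbids some angles. So every component contains a map whose free critical points are all captured, and such maps can be counted.

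Fatou trees themselves do not appear below. From \cite{CWY} we take the form of the puzzle. The main outside input is the theorem of \cite{KS}. The use of the B\"ottcher coordinates of the critical values as parameters goes back to \cite{DH-Orsay,BH,Lav}; see also \cite{DF}.

Here is the plan.

In \S\ref{sec-slice}, we construct the slice $\V_f$ and reduce Theorem \ref{main} to Theorem \ref{main-slice} by surgery.

In \S\ref{sec-puzzle}, we build a puzzle whose pieces shrink and whose graph avoids the critical orbits in the Julia set.

In \S\ref{sec-rigidity}, we define parapuzzle pieces and show that their components at $f$ shrink to $f$.

In \S\ref{sec-capture}, we capture the critical points and count the components (Proposition \ref{finite}). This is the main step.

In \S\ref{sec-lc}, we deduce the theorems. The appendix contains the statement on external angles used in \S\ref{sec-capture}.

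\section{The slice}\label{sec-slice}

We write $K(g)$, $G_g$ and $B_g$ for the filled Julia set, the Green function and the B\"ottcher coordinate of $g$, with $B_g$ tangent to the identity at $\infty$.

\subsection{Known results}

\begin{theorem}[\cite{KS}, Theorems 1.1 and 1.2; see also \cite{CDKS}]\label{KvS}
Let $f$ be admissible.
\begin{enumerate}
\item $J(f)$ is locally connected. There is a finite union $Z_*$ of repelling cycles such that every nondegenerate continuum in $J(f)$ meets $\bigcup_{n\geq0}f^{-n}(Z_*)$.
\item $J(f)$ carries no invariant line field.
\item Every polynomial topologically conjugate to $f$ is quasiconformally conjugate to $f$.
\end{enumerate}
\end{theorem}

The second sentence of (1) restates the shrinking of the puzzle pieces of \cite[\S2]{KS}, which are built from finitely many repelling cycles.

From now on $f$ is admissible. Its bounded periodic Fatou components are attracting. By Roesch--Yin \cite{RY}, every bounded Fatou component $U$ is a Jordan domain, and
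$$K(f)=U\sqcup\bigsqcup_{s\in\partial U}L_s,$$
where the \emph{limb} $L_s$ is a continuum with $L_s\cap\overline U=\{s\}$. A path in $K(f)$ can leave $L_s$ only through $s$ (see \cite[Theorem 2.1]{CWY}).

Let $a$ be the number of critical points of $f$ in the Fatou set, counted with multiplicity, and put $m=d-1-a$. If $m=0$, then $f$ is hyperbolic and lies in the interior of $\mathcal C_d$. So we assume $m\geq1$ in the proof of local connectivity.

\subsection{Analytic structure}

On the inner side of the boundary of a bounded periodic component, the return map is topologically conjugate to a power map. This gives invariant families of \emph{internal rays} and \emph{equipotentials} near these boundaries, as in \cite[\S4.1]{CWY}.

Choose in each bounded periodic component a disk bounded by an equipotential, and call their union $D_*$. We take the disks so that $f(\overline{D_*})\subset D_*$, and so that $D_*$ contains every point of a critical orbit that lies in a periodic component. Choose $n_0\geq1$ such that $D'=f^{-(n_0-1)}(D_*)$ contains all critical points in the Fatou set. Put $D=f^{-1}(D')$. Then $f(D)=D'\Subset D$. If $a=0$, these sets are empty.

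Let $\mathcal B$ be the Banach space of bounded holomorphic functions on $D$.

\begin{lemma}\label{slice}
There are a neighborhood $\mathcal N$ of $f$ and holomorphic maps $e:\mathcal N\to\C^a$ and $g\mapsto h_g\in\mathcal B$, with $e(f)=0$ and $h_f=\id$, having the following property. For $g\in\mathcal N$ and $h\in\mathcal B$ near $\id$, the equation $h\circ f=g\circ h$ holds on $D$ if and only if $e(g)=0$ and $h=h_g$.
\end{lemma}

\begin{proof}
The map $\mathcal F(g,h)=h\circ f-g\circ h$ is holomorphic from $\mathcal P_d\times\mathcal B$ to $\mathcal B$. Its derivative in $h$ at $(f,\id)$ is
$$Lv=v\circ f-f'v.$$
The operator $v\mapsto v\circ f$ is compact because $f(D)\Subset D$. The function $f'$ has $a$ zeros in $D$ and none on $\partial D$, so multiplication by $f'$ is injective with closed range of codimension $a$. Hence $L$ is Fredholm of index $-a$.

We check that $L$ is injective. Let $Lv=0$, and consider an attracting cycle. If its multiplier is nonzero, it attracts a critical point $c$ with infinite orbit. The equation gives $v(f^n(c))=0$ for all $n\geq1$, so $v$ vanishes near the cycle. If the multiplier is zero, write the vector field $v$ in a B\"ottcher coordinate of the return map. Then $v(z^\ell)=\ell z^{\ell-1}v(z)$ with $\ell\geq2$. A leading coefficient $b$ of $v$ would satisfy $b=\ell b$, so again $v$ vanishes near the cycle. Pulling back by the equation gives $v=0$ on $D$.

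So the range of $L$ has a complement $E$ of dimension $a$. Apply the implicit function theorem to $\mathcal F(g,h)=e$, with unknowns $(h,e)\in\mathcal B\times E$.
\end{proof}

We define $\V=\V_f=\{g\in\mathcal N\mid e(g)=0\}$. It is an analytic set of dimension at least $m$ at each of its points. We will shrink $\mathcal N$ when needed, keeping $\V$ connected. In particular, we may assume that $h_g$ is univalent near $\overline{D'}$. For $g\in\V$, the set $h_g(D')$ is then forward invariant and contains $a$ critical points of $g$.

\subsection{Surgery}

The next lemma is a standard quasiconformal surgery in the style of \cite{DH-PL}.

\begin{lemma}\label{surgery}
Let $\mathcal O$ be a neighborhood of $f$. Every $g\in\mathcal C_d$ close enough to $f$ is joined to a point of $\V$ by a path in $\mathcal C_d\cap\mathcal O$.
\end{lemma}

\begin{proof}
Fix a smooth function $\chi$ that equals $1$ near $\overline D$ and has compact support in $f^{-1}(D)$. For $0\leq t\leq1$, put
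$$F_t=g+t\chi\cdot(f-g).$$
The map $f$ has no critical point in $\supp\chi\setminus D$. So for $g$ near $f$, the map $F_t$ is quasiregular with dilatation $O(\|g-f\|)$. It is holomorphic off $\supp\chi\setminus D$, and it maps $\supp\chi$ into $D$. Every orbit therefore meets the nonholomorphic region at most once.

Pull back the standard structure of $D$ by the iterates of $F_t$, and extend by zero. This gives an $F_t$-invariant Beltrami coefficient of norm $O(\|g-f\|)$. It depends continuously on $t$ at almost every point. Let $\psi_t(z)=z+O(1/z)$ be its integrating map.

Then $g_t=\psi_t\circ F_t\circ\psi_t^{-1}$ is a path in $\mathcal P_d$ with $g_0=g$. It lies in $\mathcal O$ when $g$ is close to $f$. A critical orbit of $F_t$ either is a critical orbit of $g$ or is trapped in $D$, so $g_t\in\mathcal C_d$. Finally, $\psi_1$ is conformal on $D$, is uniformly close to $\id$, and satisfies $\psi_1\circ f=g_1\circ\psi_1$ there. By Lemma \ref{slice}, $g_1\in\V$.
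\end{proof}

In \S\S\ref{sec-puzzle}--\ref{sec-capture} and the appendix we mark the critical points. The marked space is again a copy of $\C^{d-1}$. We fix a marking of $f$ with $c_1,\dots,c_m\in J(f)$, and write $\V$ and $\mathcal C$ for the slice and the connectedness locus near this marked map. We call $c_1,\dots,c_m$ the \emph{free} critical points. On $\V$, only they can escape.

\section{The puzzle}\label{sec-puzzle}

\subsection{Free arcs}

An arc in $J(f)$ is \emph{free} if it meets the boundary of each bounded Fatou component in at most one point. By the limb decomposition, an arc in $J(f)$ that is not free contains a subarc of such a boundary. A Jordan curve in $K(f)$ bounds a domain inside one Fatou component, so it contains no free arc. Since $K(f)$ is locally connected, this has three consequences.
\begin{enumerate}
\item[(a)] Every interior point of a free arc separates its two ends in $K(f)$. Otherwise a detour around the point would close up a Jordan curve.
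\item[(b)] Two free arcs that leave $z$ in the same component of $K(f)\setminus\{z\}$ share an initial segment. Indeed, by (a), the points of one arc near $z$ separate $z$ from the far end of the other.
\item[(c)] A free arc with no critical point in its interior is mapped homeomorphically onto a free arc. Otherwise its image would contain a subarc of the boundary of a bounded Fatou component, and so would the arc itself.
\end{enumerate}

\begin{lemma}\label{free}
The interior of every free arc contains iterated preimages of infinitely many different cycles of cut points of $K(f)$.
\end{lemma}

\begin{proof}
For $z\in Z_*$, the set $K(f)\setminus\{z\}$ has finitely many components, one for each external ray landing at $z$ \cite[Corollary 6.7]{McM}. By (b), there are finitely many germs of free arcs starting on $Z_*$, and $f$ permutes them. Represent them by short arcs $E_1,\dots,E_r$. As the cycles are repelling, each $E_j$ has arbitrarily short initial segments that are mapped homeomorphically onto $E_j$ by iterates of $f$.

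By Theorem \ref{KvS}(1) and (c), every free arc thus has a subarc that is mapped homeomorphically onto some $E_j$ by an iterate. Write $E_i\to E_j$ if two disjoint subarcs of the interior of $E_i$ are mapped in this way onto $E_j$. Considering $r+1$ disjoint subarcs of $E_i$, we see that an arrow leaves every $E_i$. The relation is transitive.

Hence every free arc has a subarc mapped homeomorphically onto some $E_j$ with $E_j\to E_j$. The two branches form a horseshoe, so the interior of $E_j$ contains infinitely many periodic points. They are cut points by (a).
\end{proof}

\subsection{Puzzle pieces}

We consider finite unions $Z$ of repelling cycles such that:
\begin{itemize}
\item no critical orbit meets $Z$;
\item every point of $Z$ is a cut point of $K(f)$ or lies on the boundary of a bounded periodic Fatou component;
\item every such boundary contains at least two points of $Z$.
\end{itemize}
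The first condition excludes only finitely many cycles.

Let $A_0$ be the union of $\{G_f\geq1\}$, $\overline{D_*}$, $Z$, and all external and internal rays landing on $Z$. It is closed and forward invariant. Put $A_n=f^{-n}(A_0)$. The \emph{puzzle pieces} of depth $n$ are the components of $\C\setminus A_n$.

The set $A_0$ is connected and locally connected and has no cut point, so the pieces of depth $0$ are Jordan domains. No critical orbit meets $\partial A_0$. Hence all pieces are Jordan domains, and each $A_n$ is connected. Every point of the Fatou set lies in the interior of some $A_n$.

\begin{proposition}\label{shrink}
For a suitable $Z$, the maximal diameter of the pieces of depth $n$ tends to zero.
\end{proposition}

\begin{proof}
We first show that for any distinct $x,y\in J(f)$ there are $Z$ and $n$ such that no closed piece of depth $n$ contains both points.

\vspace{4pt}
\textbf{Case 1:} $x\in L_s$ and $y\in L_t$ for two different limbs of a bounded Fatou component $U$.
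\vspace{4pt}

Each arc of $\partial U\setminus\{s,t\}$ contains iterated preimages of infinitely many cycles. Choose such points $w,w'$, one in each arc, whose cycles are missed by the critical orbits. Include these cycles in $Z$. For large $n$, the set $A_n$ contains external rays landing at $w$ and $w'$ and a crosscut of $U$ joining them. This curve separates $L_s$ from $L_t$.

\vspace{4pt}
\textbf{Case 2:} $x$ and $y$ lie in the same limb of every bounded Fatou component.
\vspace{4pt}

An arc from $x$ to $y$ in $K(f)$ stays in each of these limbs, so it is free. By Lemma \ref{free}, it has an interior point $w$ that falls on a cycle of cut points missed by the critical orbits. Include this cycle in $Z$. By (a) and \cite[Theorem 6.6]{McM}, the external rays landing at $w$ separate $x$ from $y$. They lie in $A_n$ for large $n$.

\vspace{4pt}
Now choose $\varepsilon>0$ so small that an orbit which stays within $\varepsilon$ of the orbit of $z\in Z_*$, step by step, is the orbit of $z$. By Theorem \ref{KvS}(1), every nondegenerate continuum in $J(f)$ has an iterate of diameter greater than $\varepsilon$.

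The separation obtained above is an open condition on $(x,y)$, and it survives when $Z$ and $n$ are enlarged. By compactness, one pair $(Z,n)$ separates all $x,y\in J(f)$ with $|x-y|\geq\varepsilon$. The intersection of the closures of a nested sequence of pieces is a continuum in $J(f)$. Each of its iterates lies in a closed piece of depth $n$, so it is a point. Since there are finitely many pieces of each depth, the proposition follows.
\end{proof}

Fix this $Z$. Choose $\delta>0$ such that an orbit which stays within $\delta$ of the orbit of $z\in Z$, step by step, is the orbit of $z$. Fix $n_1\geq n_0$ such that all pieces of depth $n_1$ have diameter less than $\delta$, and put $A=A_{n_1}$.

\subsection{The motion of the puzzle}

\begin{lemma}\label{motion}
After shrinking $\V$, the maps $h_g|_{\overline{D'}}$ extend to embeddings $h_g:A\to\C$, for $g\in\V$, with the following properties.
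\begin{enumerate}
\item $h_g(z)$ is continuous in $(g,z)$ and holomorphic in $g$, and $h_f=\id$.
\item $h_g\circ f=g\circ h_g$ on $A$, and $h_g$ is conformal in the interior of $A$.
\item $h_g=B_g^{-1}\circ B_f$ near $\infty$, and $h_g$ maps each external ray in $A$ onto the ray of $g$ with the same angle.
\item $h_g$ extends to an orientation-preserving homeomorphism of $\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use Lemma \ref{slice} on $\overline{D'}$, the B\"ottcher coordinates on $\{G_f\geq1\}$, and the analytic continuation of the cycles on $Z$. A periodic ray landing at a repelling point persists under perturbation and moves holomorphically \cite[Lemma B.1]{GM}. To see this, one pulls back a fundamental segment finitely many times until it lies in a linearizing neighborhood, and then uses the contracting inverse branch. The same argument applies to the internal rays.

This defines $h_g$ on $A_0\cup\overline{D'}$. There is no critical point in $A\setminus D'$, so finitely many lifts by local inverse branches extend $h_g$ to $A$. This gives (1)--(3).

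The boundary of a piece moves continuously through Jordan curves. By continuity of winding numbers, the moved curve surrounds no point of $h_g(A)$. So (4) follows from the Schoenflies theorem.
\end{proof}

We write $A(g)=h_g(A)$. For a component $P$ of $\C\setminus A$, let $P(g)$ be the Jordan domain bounded by $h_g(\partial P)$. The condition $z\in P(g)$ is open in $(g,z)$, and the condition $z\in\overline{P(g)}$ is closed. For $w\in A$, we have $h_g(w)\in\overline{P(g)}$ if and only if $w\in\partial P$.

\section{Rigidity}\label{sec-rigidity}

For $1\leq i\leq m$ and $n\geq0$, let $P_{i,n}$ be the component of $\C\setminus A$ containing $f^n(c_i)$. Fix an open ball $B$ centered at $f$, with $\V\cap\overline B$ compact. The \emph{parapuzzle pieces} are
$$N_k=\left\{g\in\mathcal C\cap\V\cap\overline B\ \middle|\ g^n(c_i)\in\overline{P_{i,n}(g)}\text{ for }1\leq i\leq m,\ 0\leq n\leq k\right\}.$$
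They form a decreasing sequence of compact neighborhoods of $f$ in $\mathcal C\cap\V$.

\begin{proposition}\label{rigid}
The component of $\bigcap_kN_k$ containing $f$ is $\{f\}$.
\end{proposition}

\begin{proof}
Call this component $X_\infty$, and put $A^n(g)=g^{-n}(A(g))$.

\vspace{6pt}
\textbf{Claim 1.} For $g\in X_\infty$, no free critical orbit meets $A(g)$.
\vspace{6pt}

Suppose $g^n(c_i)=h_g(w)$ with $w\in A$. Then $f^j(w)\in\partial P_{i,n+j}$ for all $j\geq0$. So the orbit of $w$ never enters the interior of $A$. Hence $w\in A\cap J(f)$, and $w$ falls on $Z$. But $|f^{n+j}(c_i)-f^j(w)|<\delta$ for all $j$. So the orbit of $c_i$ under $f$ falls on $Z$ too, a contradiction.

\vspace{6pt}
\textbf{Claim 2.} For $g\in X_\infty$ and $n\geq0$, there is an orientation-preserving homeomorphism $\phi_n$ of $\C$ such that:
\begin{itemize}
\item $\phi_n=h_g$ on $A$, and $\phi_n$ conjugates $f|_{A^n(f)}$ to $g|_{A^n(g)}$;
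\item $\phi_n(c_i(f))$ and $c_i(g)$ lie in the same component of $\C\setminus A^n(g)$ for $i\leq m$.
\end{itemize}
Moreover, $\phi_{n+1}=\phi_n$ on $A^n(f)$.
\vspace{6pt}

Let $g_0\in X_\infty$. By Claim 1, every critical point of $g_0$ in $A^n(g_0)$ lies in the interior of $A(g_0)$. So the motion $h_g\circ h_{g_0}^{-1}$ lifts, for $g$ near $g_0$, to a motion of $A^n(g_0)$ onto $A^n(g)$. As in Lemma \ref{motion}, the lift extends to homeomorphisms of $\C$. Each free critical point stays in the moving component that contains it. The existence of $\phi_n$ is therefore a locally constant property on $X_\infty$. It holds at $f$, so it holds on all of $X_\infty$.

For the last assertion, suppose $\phi_n$ and $\phi_{n+1}$ agree on $A^{j-1}(f)$, where $1\leq j\leq n$. Then $g\circ\phi_n=g\circ\phi_{n+1}$ on $A^j(f)$. The subset of $A^j(f)$ where the two maps agree is nonempty and closed. It is open because $g$ is locally injective on $A^j(g)$ outside the interior of $A(g)$. As $A^j(f)$ is connected, they agree on all of it. Induction on $j$ proves the claim.

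\vspace{6pt}
\textbf{Claim 3.} Every $g\in X_\infty$ is admissible, and there is a topological conjugacy $\Phi_g$ from $f$ to $g$ that is conformal on the Fatou set and tangent to the identity at $\infty$.
\vspace{6pt}

For $n'\geq n$, the maps $\phi_{n'}^{-1}$ and $\phi_n^{-1}$ agree on $A^n(g)$. They send each complementary component to the same puzzle piece of $f$. By Proposition \ref{shrink}, $\phi_n^{-1}$ converges uniformly to a map $\pi$. It satisfies $\pi\circ g=f\circ\pi$ and sends critical points to critical points.

Over the Fatou set of $f$, the map $\pi$ is one-to-one and conformal. Since $\pi$ is a uniform limit of homeomorphisms, its fibers are continua, and the preimage of a simply connected domain is a simply connected domain (see \cite[\S2.2]{CT}).

Let $x\in J(f)$ have period $p$. Choose a small disk $O\ni x$ with a univalent pullback $O'\Subset O$ along the cycle. Then $\pi^{-1}(O')\Subset\pi^{-1}(O)$, and $g^p:\pi^{-1}(O')\to\pi^{-1}(O)$ is proper and has no critical point. So it is conformal. By the Schwarz lemma, $\pi^{-1}(x)$ is a single repelling point.

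Consequently, $g$ has no indifferent cycle, and its bounded attracting cycles are those in $h_g(D')$. So $\pi$ restricts to a conformal conjugacy between the Fatou sets. A fiber over a preperiodic point is a continuum with a one-point image under an iterate of $g$. Hence it is a point, and $\pi$ is a bijection between the preperiodic points of $g$ and those of $f$.

Thus $\pi$ carries any puzzle piece of $g$, bounded by equipotentials and by rays landing at preperiodic points, to a puzzle piece of $f$. It preserves the itineraries of the critical orbits through these pieces. Finite renormalizability is determined by these itineraries, so $g$ is admissible.

A fiber over a point that is not preperiodic is a continuum in $J(g)$ with no preperiodic point. By Theorem \ref{KvS}(1) applied to $g$, it is a point. So $\pi$ is a homeomorphism, and we take $\Phi_g=\pi^{-1}$.

\vspace{6pt}
\textbf{Claim 4.} $X_\infty$ is finite.
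\vspace{6pt}

By Theorem \ref{KvS}(3), there is a quasiconformal conjugacy $\psi_g$ from $f$ to $g$. The homeomorphism $\Phi_g^{-1}\circ\psi_g$ preserves orientation and commutes with $f$. So it acts on the prime ends of $\C\setminus K(f)$ by a rotation through a multiple of $1/(d-1)$. This rotation determines its restriction to $J(f)$.

Suppose $g$ and $g'$ give the same rotation. Then $\Phi_{g'}\circ\Phi_g^{-1}$ agrees on $J(g)$ with the quasiconformal map $\psi_{g'}\circ\psi_g^{-1}$, and it is conformal elsewhere. By Rickman's lemma \cite[Lemma 2]{DH-PL}, it is quasiconformal. By Theorem \ref{KvS}(2), it is affine. It is tangent to the identity at $\infty$ and conjugates two centered polynomials, so it is the identity. Hence $X_\infty$ contains at most $d-1$ polynomials, each with finitely many markings.

Being finite and connected, $X_\infty$ equals $\{f\}$.
\end{proof}

\section{Capturing the critical points}\label{sec-capture}

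The goal of this section is the following finiteness statement.

\begin{proposition}\label{finite}
Let $k\geq1$, and let $N$ be an open and closed subset of $N_k$ contained in $B$. Then $N$ has finitely many components.
\end{proposition}

We will use the following standard fact: a component of a compact metric space has arbitrarily small neighborhoods that are both open and closed.

\subsection{The maximal level}

For $g\in N$ and $i\leq m$, let $\tau_i(g)$ be the least $n\leq k$ with $g^n(c_i)\in A(g)$. If there is none, put $\tau_i(g)=k+1$. We say that $c_i$ is \emph{captured} if $\tau_i(g)\leq k$. The sets $\{\tau_i\leq t\}$ are closed.

Fix a component $X$ of $N$. Choose $g_0\in X$ minimizing $\sum_i\tau_i$, and put
$$t_i=\tau_i(g_0),\qquad I=\{i\mid t_i\leq k\},\qquad X'=\{g\in X\mid \tau_i(g)\leq t_i\text{ for all }i\}.$$
The set $X'$ is compact. By minimality, $\tau_i=t_i$ on $X'$ for every $i$.

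For $i\in I$, the allowed positions of capture form the set
$$Q_i=\{w\in A\cap K(f)\mid f^j(w)\in\partial P_{i,t_i+j}\text{ for }0\leq j\leq k-t_i\}.$$
It is a finite union of points and closed arcs of internal rays, equipotentials and their preimages. So $Q=\prod_{i\in I}Q_i$ is compact and locally connected, and it has finitely many components. Define a continuous map
$$\Psi:X'\to Q,\qquad \Psi(g)=\big(h_g^{-1}(g^{t_i}(c_i))\big)_{i\in I}.$$
For $w\in Q$, put
$$S_w=\{g\in\V\mid g^{t_i}(c_i)=h_g(w_i)\text{ for all }i\in I\}.$$
This is an analytic set of dimension at least $m-\#I$ at each of its points. On it, only the critical points $c_i$ with $i\leq m$ and $i\notin I$ can escape.

Finally, let $\mathcal U$ be the set of $g\in(\V\cap B)\setminus(N_k\setminus N)$ such that $g^n(c_i)\in P_{i,n}(g)$ for all $i\leq m$ and $n<t_i$. It is open in $\V$ and contains $X'$. Moreover,
\begin{equation}\label{inside}
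S_w\cap\mathcal U\cap\mathcal C\subset N\qquad\text{for every }w\in Q.
\end{equation}
Indeed, the conditions defining $N_k$ hold for $n<t_i$ by the definition of $\mathcal U$, and for $t_i\leq n\leq k$ by the definition of $Q_i$.

\begin{lemma}\label{all}
All free critical points are captured on $X'$, that is, $\#I=m$. Every $g\in X'$ is an isolated point of $S_{\Psi(g)}$.
\end{lemma}

\begin{proof}
Let $g\in X'$ and $w=\Psi(g)$. Let $L$ be the component of the compact set $S_w\cap N$ containing $g$. Then $L\subset X$. On $S_w\cap N$ we have $\tau_i\leq t_i$ for all $i$, so $L\subset X'\subset\mathcal U$.

Choose an open and closed subset $L'$ of $S_w\cap N$ with $L\subset L'\subset\mathcal U$. By \eqref{inside}, $L'$ is a nonempty compact set that is open in $S_w\cap\mathcal C$.

Suppose $\#I<m$. Let $\theta$ be the angle of an external ray in $A$. Apply Proposition \ref{angles} to $S=S_w\cap\mathcal U$ and $L'$. We get $g'\in\mathcal U$ such that $g'(c_i)$ lies on the ray of angle $\theta$ for every uncaptured index $i$. By Lemma \ref{motion}(3), $g'(c_i)\in A(g')$. But $t_i=k+1>1$, so $g'(c_i)\in P_{i,1}(g')$ by the definition of $\mathcal U$. This is a contradiction.

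Thus $\#I=m$, and $S_w\subset\mathcal C$. So $L'$ is a compact open subset of the analytic set $S_w$, and it is finite.
\end{proof}

\subsection{Sliding along the graph}

If $f$ has attracting cycles, the set $Q$ may contain arcs. We now move the captured points along them.

\begin{lemma}\label{slide}
The set $\Psi(X')$ is a union of components of $Q$.
\end{lemma}

\begin{proof}
The set $\Psi(X')$ is compact, so it suffices to show that it is open in $Q$. Let $g\in X'$ and $w=\Psi(g)$. By Lemma \ref{all}, there is a ball $\mathbb B$ centered at $g$ with $\V\cap\overline{\mathbb B}\subset\mathcal U$ and $S_w\cap\overline{\mathbb B}=\{g\}$. Choose a connected neighborhood $O$ of $w$ in $Q$ such that $S_{w'}\cap\partial\mathbb B=\emptyset$ for all $w'\in O$. Consider
$$Y=\{(w',g')\mid w'\in O,\ g'\in S_{w'}\cap\mathbb B\}.$$
The projection $Y\to O$ is proper. Its fibers are compact analytic sets, so they are finite. Each $S_{w'}$ is the zero set of $m$ holomorphic functions on $\V$, which depend continuously on $w'$. By fact (R) of the appendix, the projection is open.

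Hence every nonempty open and closed subset of $Y$ projects onto $O$. The fiber over $w$ is a single point, so $Y$ is connected and projects onto $O$.

The parameters $g'$ occurring in $Y$ therefore form a connected set containing $g$. They lie in $\mathcal C$, since all their free critical points are captured. By \eqref{inside} they lie in $N$, hence in $X$, and hence in $X'$. Thus $O\subset\Psi(X')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
There are finitely many vectors $(t_1,\dots,t_m)$ with entries in $\{0,\dots,k\}$. For each of them, choose one base point $w$ in each component of the corresponding set $Q$. This gives finitely many analytic sets $S_w$, chosen independently of $X$.

By Lemmas \ref{all} and \ref{slide}, every component of $N$ contains an isolated point of one of these sets. An analytic set has only finitely many isolated points in a compact set. So $N$ has finitely many components.
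\end{proof}

\section{Local connectivity}\label{sec-lc}

\begin{proof}[Proof of Theorem \ref{main-slice}]
The slice is analytic by Lemma \ref{slice}. We first work with marked critical points. Let $\mathcal O\subset B$ be an open neighborhood of $f$, and let $X_k$ be the component of $N_k$ containing $f$. The intersection of the decreasing continua $X_k$ is a continuum in $\bigcap_kN_k$. By Proposition \ref{rigid}, it is $\{f\}$. So $X_k\subset\mathcal O$ for some $k\geq1$.

Choose an open and closed subset $N$ of $N_k$ with $X_k\subset N\subset\mathcal O$. By Proposition \ref{finite}, $N$ has finitely many components, so $X_k$ is open in $N_k$. Hence $X_k$ is a connected neighborhood of $f$ in $\mathcal C\cap\V$, and it lies in $\mathcal O$.

The map that forgets the marking is continuous and open, and the marked sets are the full preimages of the unmarked ones. The unmarked statement follows.
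\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal O$ be a neighborhood of $f$. By Theorem \ref{main-slice}, there is a connected neighborhood $X\subset\mathcal O$ of $f$ in $\mathcal C_d\cap\V$. Choose a neighborhood $\mathcal O'\subset\mathcal O$ of $f$ with $\mathcal O'\cap\mathcal C_d\cap\V\subset X$.

By Lemma \ref{surgery}, every $g\in\mathcal C_d$ close to $f$ is joined to $X$ by a path in $\mathcal C_d\cap\mathcal O'$. The union of $X$ and these paths is a connected neighborhood of $f$ in $\mathcal C_d$, and it lies in $\mathcal O$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
(1) By \cite[Theorems 1.3 and 1.4]{CWY}, $K(f)$ is the maximal Fatou tree of $f$, and $f$ has no irrationally indifferent cycle. Suppose $f$ were infinitely renormalizable. A renormalization of large period would have only repelling cycles. So $f$ would have a repelling periodic point at which at least two external rays land \cite[\S2.1]{KS}. These rays still land together for nearby maps. This is impossible in $\mathcal H_d$, where Julia sets are Jordan curves. So $f$ is admissible, and Theorem \ref{main} applies.

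(2) If $f\in\mathcal S_p$ is hyperbolic, it is an interior point of the locus. Otherwise $a=m=1$. Then $\V_f$ lies in $\mathcal S_p$ and has dimension at least one. Since $\mathcal S_p$ is a smooth curve \cite{MilSp}, the two sets agree near $f$. Theorem \ref{main-slice} applies.
\end{proof}

\appendix

\section{External angles near an isolated part of the locus}

We use two facts about analytic subsets of open sets in $\C^n$; see \cite{Chirka}. The first is that a compact analytic set is finite. The second is Rouch\'e's theorem in the following form.

\begin{enumerate}
\item[(R)] Let $S$ be an analytic set of dimension at least $q$ at $g$. Let $F:S\to\C^q$ be holomorphic, with an isolated zero at $g$. Then, for any neighborhood of $g$, every holomorphic map close enough to $F$ on that neighborhood has a zero in it.
\end{enumerate}

In particular, such a map $F$ is open at $g$.

\begin{proposition}\label{angles}
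Let $S$ be a locally closed analytic set of marked polynomials, of dimension at least $q\geq1$ at each of its points. Suppose that on $S$ only the critical points $c_1,\dots,c_q$ can escape. Suppose also that $S\cap\mathcal C$ has a nonempty compact open subset $L$. Then for every small $\varepsilon>0$ and all angles $\theta_1,\dots,\theta_q$, there is $g\in S$ such that
$$G_g(c_i)=\varepsilon\quad\text{and}\quad B_g(g(c_i))=e^{d\varepsilon+2\pi\sqrt{-1}\,\theta_i}\qquad(1\leq i\leq q).$$
\end{proposition}

\begin{proof}
Choose a relatively compact open set $\Omega\subset S$ with $L\subset\Omega$ and $\overline\Omega\cap\mathcal C=L$. For small $\varepsilon$, we have $\max_iG_g(c_i)>2\varepsilon$ on $\partial\Omega$. So
$$T=\{g\in\Omega\mid G_g(c_i)=\varepsilon\text{ for }1\leq i\leq q\}$$
is compact.

We first show that $T$ is nonempty. Put $F_n(g)=(g^n(c_1),\dots,g^n(c_q))$. There is a constant $C$ such that
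\begin{equation}\label{green}
\big|\log^+|g^n(c_i)|-d^nG_g(c_i)\big|\leq C
\end{equation}
for all $g\in\overline\Omega$, $i$ and $n$. Let $\Delta_n$ be the polydisk of radius $\exp(3\varepsilon d^n/2)$ about $0$. For large $n$, \eqref{green} gives $F_n(L)\subset\Delta_n$ and $F_n(\partial\Omega)\cap\overline{\Delta_n}=\emptyset$.

So $F_n:\Omega\cap F_n^{-1}(\Delta_n)\to\Delta_n$ is a proper map with nonempty domain. Its fibers are finite, so it is open by (R), and therefore onto. Choose $g_n\in\Omega$ with $g_n^n(c_i)=\exp(\varepsilon d^n)$ for all $i$. By \eqref{green}, every limit point of $(g_n)$ lies in $T$.

For $g$ near $T$, each of the critical values $g(c_1),\dots,g(c_q)$ has larger potential than every critical point. So
$$\beta(g)=\big(B_g(g(c_1)),\dots,B_g(g(c_q))\big)$$
is holomorphic on a neighborhood of $T$ in $\Omega$. The preimage of the torus $\mathbb T=\{|z_i|=e^{d\varepsilon}\text{ for all }i\}$ under $\beta$ is exactly $T$.

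The fibers over points of $\mathbb T$ are therefore compact analytic sets, hence finite. By (R), $\beta(T)$ is open in $\mathbb T$. It is also compact and nonempty. Since $\mathbb T$ is connected, $\beta(T)=\mathbb T$.
\end{proof}

\end{document}
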